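\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\Int}{\mathrm{Int\,}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Op}{{\mathcal O}{\it p}\,}

\begin{document}

\title{The Giroux correspondence for families of pages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pages of the strongly Weinstein open books which support a closed contact manifold of any dimension form a contractible space, when ordered by positive stabilization. This extends the existence and uniqueness theorems of Giroux and of Breen, Honda and Huang to families with any number of parameters.
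\end{abstract}
\maketitle

\section{Introduction}

By a \emph{page} of a closed connected co-oriented contact manifold we mean a page of a supporting open book which is \emph{strongly Weinstein}, that is, all of whose pages are Weinstein (precise definitions are in Section \ref{sec:pages}). Giroux \cite{Gi} proved that pages exist. The approximation of hypersurfaces by convex ones, due to Honda and Huang \cite{HH} and reproved by Eliashberg and Pancholi \cite{EP}, led to a second proof of this. It also led to the theorem of Breen, Honda and Huang \cite{BHH} that any two pages are related by positive stabilizations, destabilizations and deformations. For dimension $3$ see also Licata and V\'ertesi \cite{LV}.

These results concern one contact manifold at a time. They do not compare two different sequences of moves, and so do not apply to the homotopy types of spaces of contact structures, contactomorphisms or Legendrians. For that one needs pages in families.

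A bundle of contact manifolds need not contain a global family of pages, see Remark \ref{rem:Hopf}. We therefore consider \emph{atlases}. An atlas consists of families of pages over the members of an open cover of the base, such that on every overlap one of the two pages is a multiple positive stabilization of the other.

\begin{theorem}\label{thm:main}
Let $E\to B$ be a bundle of closed connected contact manifolds of dimension $2n+1\geq 3$ over a manifold $B$. Then $E$ has an atlas of pages. Moreover, any atlas given near a closed subset of $B$ extends to $B$.
\end{theorem}

The pages of a fixed $(M,\xi)$, ordered by stabilization, have a classifying space $B\cP(M,\xi)$, see Section \ref{sec:atlases}. The theorems quoted above correspond to its being non-empty and connected.

\begin{corollary}\label{cor:contractible}
The space $B\cP(M,\xi)$ is contractible.
\end{corollary}

\begin{corollary}\label{cor:Legendrian}
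Let $L$ be a closed manifold and $f_b:L\to M$, $b\in B$, a smooth family of Legendrian embeddings. Then $M\times B$ has an atlas in which every page over $b$ contains $f_b(L)$ as a part of its skeleton.
\end{corollary}

The proof in \cite{BHH} classifies the bifurcations in $2$-parameter families of characteristic foliations. We do not continue that classification to more parameters. We use the relative theorem of \cite{BHH} in a single fiber, together with the fact that skeleta of pages can be made disjoint, and obtain the rest by induction on the number of parameters. Overlapping local choices which are made disjoint also underlie the blocking collections of \cite{EP}, and the contractible spaces of surgery data of Galatius and Randal-Williams \cite{GRW}. Atlases are a variant of the cocycles of Madsen and Weiss \cite{MW}.

The result has two limitations. First, it is a theorem about pages. Each page in an atlas belongs to a supporting open book, but we do not assert that the fibrations of their complements can be chosen coherently over $B$. Second, we do not settle Question 1.1.10 of \cite{BHH}, on open books of which only one page is known to be Weinstein; compare Remark \ref{rem:weak}.

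\section{Weinstein hypersurfaces}\label{sec:ribbons}

This section and the next fix terminology and collect standard facts; our general reference is \cite{CE}. Small perturbations are always $C^\infty$-small. We write $\Op X$ for an unspecified open neighborhood of a closed set $X$, and $\Int V$ for $V\setminus\p V$.

\subsection{Lyapunov functions}

A function $f$ is \emph{Lyapunov} for a vector field $Z$ if $df(Z)\geq c(|Z|^2+|df|^2)$ for some $c>0$.

\begin{lemma}\label{lm:Lyapunov}
Let $Z$ be a vector field on a compact manifold $V$, outwardly transverse to $\p V$, whose zeroes are non-degenerate and hyperbolic. It has a Morse Lyapunov function which is constant on $\p V$ if and only if
\begin{itemize}
\item[(L1)] every trajectory starts at a zero, and ends at a zero or on $\p V$;
\item[(L2)] the zeroes can be numbered so that the number increases along every non-constant trajectory which joins two zeroes.
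\end{itemize}
The critical values can be made to increase in the order given by (L2).
\end{lemma}

For closed manifolds this is \cite[Lemma 2.1]{EP}. The proof builds the function one handle at a time, and it is the same in our case. The existence of a Morse Lyapunov function is stable under small perturbations of $Z$: once the zeroes are moved back by a small diffeomorphism, the old function still works.

\subsection{Ribbons}

A \emph{Weinstein hypersurface} in $(M^{2n+1},\xi)$ is a compact hypersurface $V$ together with the restriction $\lambda$ to $V$ of a contact form, such that $(V,\lambda)$ is a Liouville domain whose Liouville field $Z$ has a Morse Lyapunov function. For $T\geq0$ we denote by $V^T$ the image of $V$ under the time $-T$ flow of $Z$. The \emph{skeleton} $K=\bigcap_TV^T$ is the set of points whose forward trajectory stays in $V$. It is the union of the stable manifolds of the zeroes. These are isotropic, and so have dimension $\leq n$.

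A \emph{ribbon} is the germ of a Weinstein hypersurface along its skeleton. It may be empty. We write $R\subset R'$ if there are representatives $(V,\lambda)$, $(V',\lambda')$ with $V\subset V'$ and $\lambda=\lambda'|_V$. For arbitrary representatives one then has $V^T\subset\Int V'$ when $T$ is large. No trajectory enters $V$ from outside, so by Lemma \ref{lm:Lyapunov} the ribbon $R'$ is obtained from $R$ by attaching Weinstein handles.

Let $E\to B$ be a bundle with contact fibers $(M_b,\xi_b)$. A \emph{family of ribbons} is locally given by a smooth family of Weinstein hypersurfaces $V_b\subset M_b$, considered as a germ along the closed set $\bigcup K_b\subset E$. Inclusion of families means that locally there are smooth families of representatives with $V_b\subset V_b'$.

\begin{lemma}\label{lm:spread}
Let $V_b$ be a smooth family of Weinstein hypersurfaces, and $V'\subset M_{b_0}$ a Weinstein hypersurface whose interior contains $V_{b_0}$, with the same Liouville form. Then $V'$ extends to a smooth family $V'_b$, $b\in\Op b_0$, which contains $V_b$ in the same sense.
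\end{lemma}

\begin{proof}
Extend the isotopy $V_b$ to an isotopy $V'_b$ of $V'$. Let $\alpha_b$ be contact forms which restrict to $\lambda_b$ on $V_b$. The Liouville form of $V'$ is $u\,\alpha_{b_0}|_{V'}$, where $u>0$ and $u=1$ on $V_{b_0}$. Transport $u$ by the isotopy. The forms $u\,\alpha_b|_{V'_b}$ are Weinstein for $b$ close to $b_0$.
\end{proof}

\section{Pages and stabilization}\label{sec:pages}

\subsection{Open books}

An abstract open book $(W,\phi)$ consists of a Weinstein domain $(W,\lambda)$ and an exact symplectomorphism $\phi$ equal to the identity near $\p W$. It is \emph{strongly Weinstein} if $\lambda$ and $\phi^*\lambda$ are joined by a Weinstein homotopy of primitives of $d\lambda$, fixed near $\p W$. Birth-death points are allowed in Weinstein homotopies. In the associated contact manifold $\mathrm{OB}(W,\phi)$ this homotopy is the family of Liouville forms on the pages. \emph{All open books below are strongly Weinstein.}

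A ribbon in $M$ is a \emph{page} if, for some representative $V$ and some open book $(V,\phi)$, the inclusion of $V$ extends to a contactomorphism $\mathrm{OB}(V,\phi)\to M$. We call $\phi$ a \emph{monodromy} of the page, and often use one letter for a page and its representative.

A Lagrangian disc $\Delta\subset W$ with Legendrian boundary is \emph{regular} if after a Weinstein homotopy it is tangent to the Liouville field \cite{EGL}. Attach a Weinstein handle $h$ along $\p\Delta$, and let $\tau$ be the positive Dehn twist about the union of $\Delta$ and the core of $h$. Either of the open books
\[
(W\cup h,\ \tau\circ\phi),\qquad (W\cup h,\ \phi\circ\tau)
\]
is called a \emph{stabilization} of $(W,\phi)$ along $\Delta$. We use the following standard properties of this operation, see \cite{Gi} and \cite[Sections 1.1 and 1.2]{BHH}.

\begin{lemma}\label{lm:stab}
A stabilization of a strongly Weinstein open book is strongly Weinstein. If $W\subset M$ is a page with monodromy $\phi$, then its inclusion extends to an embedding of $W\cup h$ as a page with the stabilized monodromy.
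\end{lemma}

We need to keep track of a smaller page inside a larger one. An open book \emph{marked} by $V$ is a triple $(W,\phi,j)$, where $j$ is an exact symplectic embedding of $V$ into the completion of $W$. Marked open books are \emph{equivalent} if they are related by isomorphisms and deformations; in a deformation, $W$ undergoes a Weinstein homotopy. A stabilization inherits the marking. By Moser's argument a regular disc can be carried along a deformation. Hence, if two marked open books are equivalent, then each stabilization of the first is equivalent to a stabilization of the second.

\begin{definition}\label{def:order}
Let $V\subset V'$ be pages. Write $V\to V'$ if $V'$ has a monodromy $\phi'$ such that $(V',\phi')$, marked by the inclusion of $V$, is equivalent to the result of $k\geq0$ successive stabilizations of an open book of the form $(V,\phi,\Id)$. We denote by $\preceq$ the partial order generated by $\to$. If $V\preceq V'$, we say that $V'$ is a \emph{multiple positive stabilization} of $V$.
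\end{definition}

\begin{lemma}\label{lm:open}
The property of being a page, and the property $V\preceq V'$ of a pair $V\subset V'$, are preserved by small perturbations of the Weinstein hypersurfaces and of the contact structure.
\end{lemma}

\begin{proof}
By Gray's theorem we may keep the contact structure fixed. Choose a supporting open book with page $V$ and an adapted contact form. A perturbation of $V$ is realized by applying a small diffeomorphism to the open book and multiplying the form by a function close to $1$. Both changes can be supported in a thin neighborhood of $V$. This neighborhood misses the binding and meets only pages close to $V$. Those have Morse Lyapunov functions, and so remain Weinstein. This proves the first claim.

Applied to $V'$, the same construction shows that a perturbation of a pair $V\subset V'$ deforms the corresponding marked open book. Thus $V\to V'$ is preserved. Finally, in a chain $V\to V_1\to\dots\to V'$ the intermediate pages persist as Liouville subdomains of the perturbed $V'$.
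\end{proof}

\subsection{Atlases}\label{sec:atlases}

For families of pages, $V\preceq V'$ means that $V\subset V'$ and $V_b\preceq V'_b$ for all $b$. Two families are \emph{comparable} at $b$ if on $\Op b$ one of them is $\preceq$ the other.

\begin{definition}
An \emph{atlas} over an open set $U\subset B$ is a locally finite open cover $\{U_\alpha\}$ of $U$, together with families of pages $V_\alpha$ over $U_\alpha$, such that $V_\alpha$ and $V_\beta$ are comparable at all points of $U_\alpha\cap U_\beta$.
\end{definition}

We identify atlases which have the same set of germs of families at each point. So for closed sets $X,Y$, atlases over $\Op X$ and $\Op Y$ which agree over $\Op(X\cap Y)$ define an atlas over $\Op(X\cup Y)$.

\begin{remark}\label{rem:Hopf}
The Hopf fibration $S^7\to S^4$ is a bundle of standard contact $3$-spheres, since its structure group is $SU(2)$. It has no global family of pages. Indeed, the zeroes of their Liouville fields would form a covering of $S^4$, and thus give a section.
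\end{remark}

For fixed $(M,\xi)$ let $\cP(B)$ be the poset of families of pages in $M\times B$. This is a sheaf of posets on the category of manifolds. Evaluating it on the extended simplices gives a simplicial poset, and $B\cP(M,\xi)$ is the realization of its nerve, as in \cite{MW}.

\section{Construction of atlases}

\subsection{Main proposition}

For the induction we need atlases whose pages stabilize several given pages at once.

A \emph{background} $\cD=(R;P_1,\dots,P_m)$, $m\geq0$, consists of a family of ribbons $R$ and families of pages $P_i\subset R$. A family of pages $V$ is a \emph{bound} for $\cD$ if $R\subset V$ and $P_i\preceq V$ for all $i$. An atlas \emph{bounds} $\cD$ if all its members do. If $V$ is a bound and $V\preceq V'$, then $V'$ is a bound too.

\begin{prop}\label{prop:main}
Let $\sigma\subset B$ be a smoothly embedded $d$-simplex, $\cD$ a background over $\Op\sigma$, and $\cA$ an atlas over $\Op\p\sigma$ which bounds $\cD$. Then there is an atlas over $\Op\sigma$ which bounds $\cD$ and agrees with $\cA$ over $\Op\p\sigma$.
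\end{prop}

\subsection{Plan of the proof of Proposition \ref{prop:main}}

In Section \ref{sec:independent} we show that two ribbons containing $R$ can be perturbed so that their union is again a ribbon. In Section \ref{sec:zero} we deduce from \cite{HH,BHH} that every background has a bound near any given point. This is the case $d=0$.

The induction step is in Section \ref{sec:induction}. We cover $\sigma$ by local bounds, any two of which are either comparable or have a union. These unions serve as new backgrounds. The induction hypothesis provides an atlas bounding them over the $(d-1)$-skeleton of a fine triangulation. Each $d$-simplex is then filled in by a single one of the local bounds.

\section{Independent ribbons}\label{sec:independent}

Throughout this section $R\subset R_1,R_2$ are ribbons with skeleta $K$, $K_1$, $K_2$. We fix representatives $V,V_1,V_2$ such that $V$ lies in the interiors of both $V_1$ and $V_2$. We say that $R_1$ and $R_2$ are \emph{independent} (over $R$) if $K_1\cap K_2=K$.

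\subsection{Unions}

\begin{lemma}\label{lm:criterion}
The following conditions are equivalent:
\begin{itemize}
\item[a)] $R_1$ and $R_2$ are independent;
\item[b)] $K_1\setminus\Int V$ and $K_2\setminus\Int V$ are disjoint;
\item[c)] $V_1^T\setminus\Int V$ and $V_2^T\setminus\Int V$ are disjoint for large $T$.
\end{itemize}
In particular, independence is preserved by small perturbations of the triple $(V,V_1,V_2)$.
\end{lemma}

\begin{proof}
Since $K\subset\Int V$, a) implies b). The two Liouville fields agree on $V$. So the forward trajectory of a point of $K_1\cap K_2\cap(V\setminus K)$ stays in both skeleta until it reaches $\p V$. Thus b) implies a). The compact sets $V_i^T\setminus\Int V$ decrease to $K_i\setminus\Int V$, so b) and c) are equivalent. For fixed $T$, condition c) is open.
\end{proof}

\begin{lemma}\label{lm:union}
If $R_1$ and $R_2$ are independent, there is a ribbon $R_1\cup R_2$ with skeleton $K_1\cup K_2$ which contains $R_1$ and $R_2$. It is contained in every ribbon which contains both. The same holds for families.
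\end{lemma}

\begin{proof}
After shrinking $V$ we may assume that $V_1$ and $V_2$ coincide near $V$. Take $T$ as in Lemma \ref{lm:criterion}c), and put $A=V\cup V_1^T\cup V_2^T$. Near any of its points, $A$ is contained in $V_1$ or in $V_2$. Hence $A$ lies in a smooth hypersurface, on which the two Liouville forms combine to a form $\lambda$. Given a contact form $\alpha$, we have $\lambda=u\alpha$ on this hypersurface for a smooth function $u>0$. Indeed, $u$ exists locally, and it is unique because the zeroes of $\lambda$ are isolated. So $\lambda$ is the restriction of a contact form.

The backward Liouville flow takes each of the three pieces of $A$ into its own interior. By rounding the corners of $A$ we obtain a Liouville domain. Consider a forward trajectory which stays in $A$. Either it stays in $V$, and then it lies in $K$. Or from some moment on it stays in one of the two disjoint closed sets $V_i^T\setminus\Int V$, and then it lies in $K_i$. So the skeleton is $K_1\cup K_2$.

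Every backward trajectory stays in $V_1$ or in $V_2$. Together with the above, this gives (L1). A trajectory which ends at a zero in $V_i$ lies entirely in $V_i$, and the same is true for $V$. We therefore get (L2) by listing first the zeroes in $V$, then those in $V_1\setminus V$, and then those in $V_2\setminus V$, each group in its original order. By Lemma \ref{lm:Lyapunov} our domain is Weinstein.

If a Weinstein hypersurface contains the ribbons $R_1$ and $R_2$, it contains $A$ once $V$ is small and $T$ is large. Finally, in a family the choices made over one point remain valid over nearby points, and the resulting germ does not depend on them.
\end{proof}

By repeating the construction we define the union of finitely many pairwise independent ribbons.

\subsection{General position}

\begin{lemma}\label{lm:generic}
There are arbitrarily small perturbations of the Weinstein hypersurface $V_1$, fixed on $V$, which make $R_1$ and $R_2$ independent.
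\end{lemma}

\begin{proof}
Near any compact subset of a contact manifold, the tangent spaces are spanned by finitely many contact vector fields, supported in a prescribed neighborhood of that subset. By Sard's theorem, the small contactomorphisms which these fields generate put immersed submanifolds in general position there. We use this twice.

\smallskip\noindent{\sl Step 1.} Let $\Gamma=\p V$ and $\Lambda_i=K_i\cap\Gamma$. Stable manifolds are transverse to $\Gamma$, so $\Lambda_i$ is a finite union of immersed manifolds of dimension $\leq n-1$. Since $\dim\Gamma=2n-1$, there is a small contact Hamiltonian $G$ on $\Gamma$ whose time one map $\gamma$ satisfies $\gamma(\Lambda_1)\cap\Lambda_2=\varnothing$.

Take a collar $\Gamma\times[0,\delta]\subset\Int V_1\setminus\Int V$ on which $\lambda_1=e^s\beta$, where $\beta=\lambda_1|_\Gamma$. Let $\chi(s)$ be equal to $1$ near $0$ and to $0$ near $\delta$. Let $\Phi$ be the time one map of the Hamiltonian $\chi(s)e^sG$ on the symplectization of $\Gamma$. For small $G$ it is the lift of $\gamma$ near $s=0$ and the identity near $s=\delta$. Since the Hamiltonian is homogeneous near $s=0$ and vanishes near $s=\delta$, we have $\Phi_*\lambda_1=\lambda_1+dh$, where $h$ is small and vanishes near both ends of the collar.

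The Liouville trajectory of $\lambda_1+dh$ through $(x,\delta)$ passes through $(\gamma(x),0)$. So the skeleton of this form meets $\Gamma$ along $\gamma(\Lambda_1)$. A Reeb flow identifies a thickening of $V_1$ with $(V_1\times(-\eps,\eps),\,dz+\lambda_1)$, and there $\lambda_1+dh$ is the form induced on the graph $\{z=h\}$. Replacing $V_1$ by this graph, we achieve $K_1\cap K_2\cap\Gamma=\varnothing$.

\smallskip\noindent{\sl Step 2.} Put $X_i=K_i\setminus\Int V$. These sets meet $V$ only along $\Gamma$, so the compact set $X_1\cap X_2$ is now disjoint from $V$. Choose neighborhoods $X_1\cap X_2\subset O'\Subset O$ in $M$ with $O\cap V=\varnothing$. For every sufficiently small contactomorphism $g$ supported in $O$ we have $g(X_1)\cap X_2\subset O'$. As $n+n<\dim M$, we can choose $g$ so that this intersection is empty. By Lemma \ref{lm:criterion}, the hypersurface $(g(V_1),g_*\lambda_1)$ is as required.
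\end{proof}

\section{The case of a single fiber}\label{sec:zero}

\subsection{Partial open books}

A partial open book consists of a Weinstein domain $W$, a union of handles $S\subset W$ whose complement is a Weinstein domain, and a partial monodromy $\psi:S\to W$. It describes a contact manifold with convex boundary, the two halves of which are $W\setminus S$ and $W\setminus\psi(S)$. It is strongly Weinstein if all its pages are Weinstein, with birth-death points allowed. We refer to \cite[Section 1.2]{BHH} for details. The following is our main external input.

\begin{theorem}[{\cite{HH}, \cite[Theorem 1.2.4]{BHH}}]\label{thm:BHH}
Let $N$ be a compact co-oriented contact manifold with Weinstein convex boundary.
\begin{enumerate}
\item $N$ is supported by a strongly Weinstein partial open book.
\item Any two such partial open books are related by stabilizations and destabilizations along regular discs, strongly Weinstein homotopies, and conjugations (changes of the reference page and of its parametrization).
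\end{enumerate}
\end{theorem}

In \cite{BHH} the proof of (2) is written out for closed manifolds, and the relative case is stated to have an identical proof. We need the theorem in the following form.

\begin{corollary}\label{cor:closed}
\begin{itemize}
\item[a)] Every ribbon in $M$ is contained in a page.
\item[b)] Let $V\subset V'$ be pages and $\phi'$ a monodromy of $V'$. Then $(V',\phi')$, marked by the inclusion of $V$, is related to some $(V,\phi,\Id)$ by stabilizations, destabilizations and equivalences of marked open books.
\end{itemize}
\end{corollary}

\begin{proof}
Let $V$ be a Weinstein hypersurface. Let $N$ be the complement of its Reeb thickening $V\times(-\eps,\eps)$, with corners rounded. The boundary of $N$ is Weinstein convex, and both its halves are copies of $V$. Gluing the thickening back completes a strongly Weinstein partial open book of $N$ to a strongly Weinstein open book of $M$. Its page is $V\cup S$, and so it is marked by $V$. This and Theorem \ref{thm:BHH}(1) prove a).

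Under this completion, the moves of Theorem \ref{thm:BHH}(2) become the moves listed in b). The open book $(V',\phi')$ is the completion of a partial open book in which $S$ consists of the handles of $V'\setminus V$. Since $V$ is itself a page, $N$ also has a partial open book with $S=\varnothing$. We apply Theorem \ref{thm:BHH}(2) to these two.
\end{proof}

\subsection{Existence of bounds}

\begin{lemma}\label{lm:common}
For any pages $V\subset V'$ there is a page $V''$ with $V'\preceq V''$ and $V\preceq V''$.
\end{lemma}

\begin{proof}
We first show that two stabilizations of one marked open book $(W,\phi,j)$ have, up to equivalence, a common stabilization. The monodromy $\phi\circ\tau$ obtained from a disc $\Delta$ equals the monodromy $\tau'\circ\phi$ obtained from $\phi(\Delta)$. Moreover, $\phi$ and $\phi^{-1}$ take regular discs to regular discs, because $\lambda$ and $\phi^*\lambda$ are Weinstein homotopic. So we may write the two stabilizations as
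\[
(W\cup h_1,\ \tau_1\circ\phi,\ j)\quad\text{and}\quad (W\cup h_2,\ \phi\circ\tau_2,\ j).
\]
After a small isotopy their discs $\Delta_1,\Delta_2$ have disjoint boundaries. Each disc then remains regular when the other handle is attached. Hence
\[
(W\cup h_1\cup h_2,\ \tau_1\circ\phi\circ\tau_2,\ j)
\]
is a stabilization of the first along $\Delta_2$, and of the second along $\Delta_1$.

Thus, in a sequence of moves between equivalence classes, a destabilization followed by a stabilization can be replaced by a stabilization followed by a destabilization. After finitely many such replacements all the stabilizations come first.

We apply this to the sequence given by Corollary \ref{cor:closed}b). It follows that some iterated stabilization $(V'',\phi'')$ of $(V',\phi')$ is equivalent, as an open book marked by $V$, to an iterated stabilization of $(V,\phi,\Id)$. By Lemma \ref{lm:stab} the inclusion of $V'$ extends to an embedding of $V''$ as a page with monodromy $\phi''$. Then $V'\preceq V''$ and $V\to V''$.
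\end{proof}

\begin{prop}\label{prop:bounds}
Let $\cD=(R;P_1,\dots,P_m)$ be a background over $\Op b_0$, and let $d\geq0$. Then over $\Op b_0$ there are bounds $Q_0,\dots,Q_d$ for $\cD$ which are pairwise independent over $R$.
\end{prop}

\begin{proof}
We first work in the fiber over $b_0$. By Corollary \ref{cor:closed}a) there is a page $W_0\supset R$. Given $W_{i-1}\supset R\supset P_i$, Lemma \ref{lm:common} provides a page $W_i$ with $W_{i-1}\preceq W_i$ and $P_i\preceq W_i$. By transitivity $Q_0:=W_m$ is a bound.

Once $Q_0,\dots,Q_{k-1}$ are chosen, use Lemma \ref{lm:generic} to find a small perturbation $Q_k$ of $Q_0$ which is independent of $Q_0\cup\dots\cup Q_{k-1}$. It is a bound by Lemma \ref{lm:open}. Finally, extend each $Q_k$ to nearby fibers by Lemma \ref{lm:spread}. By Lemmas \ref{lm:open} and \ref{lm:criterion}, the extensions are pairwise independent bounds over $\Op b_0$.
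\end{proof}

In particular, Proposition \ref{prop:main} holds for $d=0$.

\section{From local bounds to an atlas}\label{sec:induction}

\subsection{Covering a simplex by bounds}

We use the notation of Proposition \ref{prop:main} and denote by $R$ the ribbon of $\cD$. Independence always means independence over $R$. Interiors of subsets of $\sigma$ are taken relative to $\sigma$.

\begin{lemma}\label{lm:cover}
Suppose that over $\Op\sigma$ there are pairwise independent bounds $Q_0,\dots,Q_d$ for $\cD$, and that these bounds and $R$ have smooth families of representatives there. Then there are finitely many compact sets $C_a\subset\sigma$ whose interiors cover $\sigma$, and bounds $F_a$ for $\cD$ over $\Op C_a$, with the following properties. Each index $a$ is either \emph{old} or \emph{new}, and
\begin{itemize}
\item[(i)] if $a$ is old, then $F_a$ is the restriction of a member of $\cA$;
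\item[(ii)] if $a$ is new, then $C_a\cap\p\sigma=\varnothing$;
\item[(iii)] if $a$ is new and $a'\neq a$, then $F_a$ and $F_{a'}$ are independent over every point of $C_a\cap C_{a'}$.
\end{itemize}
\end{lemma}

\begin{proof}
For the old indices take finitely many compact sets whose interiors cover $\p\sigma$, each contained in the domain of a member $F_a$ of $\cA$. Let $X\subset\sigma\setminus\p\sigma$ be the complement of these interiors.

By compactness we can shrink the representatives $V_b$ of $R$ so that, for every $b\in\sigma$, $V_b$ lies in the interior of each $Q_k(b)$, and of a representative of each old $F_a(b)$ with $b\in C_a$. Lemma \ref{lm:criterion} and compactness then give an $\eps>0$ with the following property. For $b\in\sigma$ and $k\neq l$, any $\eps$-small perturbations of $Q_k(b)$ and $Q_l(b)$ which contain $V_b$ are independent.

Fix $x\in X$ and $k\in\{0,\dots,d\}$. The old pages $F_a(x)$ with $x\in C_a$ are totally ordered. By Lemma \ref{lm:generic}, an arbitrarily small perturbation of $Q_k(x)$, fixed on $V_x$, is independent of the largest of them, and hence of all of them. (If there are none, we do not perturb.) Extend it by Lemma \ref{lm:spread} to a family $Q_{k,x}$ containing the domains $V_b$. By Lemmas \ref{lm:open} and \ref{lm:criterion}, $x$ has a neighborhood $U_x$, disjoint from $\p\sigma$, such that
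\begin{itemize}
\item $U_x$ meets only those old sets $C_a$ which contain $x$;
\item for all $k$, over $U_x$ the family $Q_{k,x}$ is a bound, is $\eps$-close to $Q_k$, and is independent of the corresponding old families $F_a$.
\end{itemize}

Since $\dim\sigma=d$, the set $X$ is covered by the interiors of finitely many compact sets with the following properties: each lies in some $U_x$, and they are colored by $0,\dots,d$ so that distinct sets of one color are disjoint. For instance, take a fine triangulation of $\sigma$. Slightly shrink the open stars of the vertices of its barycentric subdivision, and keep those which meet $X$. Give the color $k$ to the star of the barycenter of a $k$-simplex.

These are the new sets $C_a$. If $C_a\subset U_x$ has color $k$, put $F_a=Q_{k,x}$. For old $a'$, property (iii) follows from the choice of $U_x$. If $a'$ is new and $C_a\cap C_{a'}\neq\varnothing$, then the two colors differ, and (iii) follows from the choice of $\eps$.
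\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $d\geq1$, and assume the proposition for all simplices of dimension $<d$ and all backgrounds.

By Proposition \ref{prop:bounds}, every $d$-simplex of a fine enough subdivision of $\sigma$ satisfies the hypothesis of Lemma \ref{lm:cover}. By induction, $\cA$ extends over a neighborhood of the $(d-1)$-skeleton of this subdivision. So we may assume that $\sigma$ itself satisfies the hypothesis. Let $C_a$ and $F_a$ be given by the lemma.

\smallskip\noindent{\sl Step 1. New backgrounds.}
Choose compact sets $C'_a$, each in the interior of $C_a$, whose interiors still cover $\sigma$. Triangulate $\sigma$ so finely that
\begin{itemize}
\item every $d$-simplex lies in some $C'_a$;
\item if the closed star of a simplex meets $C'_a$, then it lies in $C_a$.
\end{itemize}
For a simplex $\rho$ let $I(\rho)$ be the set of those $a$ for which the closed star of $\rho$ meets $C'_a$. It is non-empty, and $I(\rho')\supset I(\rho)$ when $\rho'$ is a face of $\rho$.

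The families $F_a$, $a\in I(\rho)$, are all defined over $\Op\rho$. The old ones are totally ordered, and each new one is independent of all the others. Let $R_\rho$ be the union, in the sense of Lemma \ref{lm:union}, of the new ones and the largest old one, if any. Define a background over $\Op\rho$ by
\[
\cD_\rho=\bigl(R_\rho;\ F_a,\ a\in I(\rho)\bigr).
\]
A bound for $\cD_\rho$ is $\succeq$ some $F_a$, and is therefore a bound for $\cD$. If $\rho'$ is a face of $\rho$, then $R_\rho\subset R_{\rho'}$ near $\rho'$ by Lemma \ref{lm:union}. Hence, near $\rho'$, a bound for $\cD_{\rho'}$ is a bound for $\cD_\rho$.

\smallskip\noindent{\sl Step 2. Simplices of dimension $<d$.}
We set $\cA$ aside and construct an atlas $\cW$ near the whole $(d-1)$-skeleton, including $\p\sigma$. It will bound $\cD_\rho$ near each simplex $\rho$ of this skeleton. We proceed by increasing dimension. If $\cW$ has been constructed near the proper faces of $\rho$, then by Step 1 it bounds $\cD_\rho$ over $\Op\p\rho$. The induction hypothesis, applied to $\rho$ and $\cD_\rho$, extends it over $\Op\rho$.

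\smallskip\noindent{\sl Step 3. Simplices of dimension $d$.}
Let $\rho$ be a $d$-simplex, and choose $a$ with $\rho\subset C'_a$. Then $a\in I(\rho')$ for every face $\rho'$ of $\rho$. So over a neighborhood $U$ of $\p\rho$, all members of $\cW$ are $\succeq F_a$. Add to $\cW|_U$ the restriction of $F_a$ to a neighborhood of $\rho\setminus U$ whose closure misses $\p\rho$. The result is an atlas over $\Op\rho$ which agrees with $\cW$ near $\p\rho$. Doing this for every $\rho$, we extend $\cW$ to an atlas over $\Op\sigma$ which bounds $\cD$.

\smallskip\noindent{\sl Step 4. Matching $\cW$ with $\cA$.}
The compact sets $C'_a\cap\p\sigma$ cover $\p\sigma$, and by (ii) they are non-empty only for old $a$. By Step 2, each of them has an open neighborhood $G_a\subset B$ over which $F_a$ belongs to $\cA$ and all members of $\cW$ are $\succeq F_a$. The families $F_a|_{G_a}$ form an atlas $\cA'$ over $G=\bigcup G_a$. Each of its members is comparable with all members of $\cA$ and with all members of $\cW$, wherever both are defined.

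Choose a neighborhood $G'\Subset G$ of $\p\sigma$. Take together $\cA$ over $G'$, the atlas $\cA'$ over $G$, and $\cW$ over the complement of $\overline{G'}$. The first and the third of these have disjoint domains, so the result is an atlas over $\Op\sigma$. It bounds $\cD$, and it agrees with $\cA$ over $G'$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove a little more. Let $R$ be a family of ribbons over $B$, possibly empty. Let $A\subset B$ be closed, and $\cA$ an atlas over $\Op A$ whose pages contain $R$. We claim that $\cA$ extends to an atlas over $B$ with the same property.

Triangulate $B$ so that the simplices which meet $A$ lie in the domain of $\cA$. These simplices and their faces form a subcomplex containing $A$. Extend $\cA$ over the remaining simplices, in order of increasing dimension, by Proposition \ref{prop:main}. As the background use $R$, with $m=0$.
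\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Legendrian}]
Fix a Weinstein structure on a disc cotangent bundle of $L$ whose skeleton is the zero section. It is realized by a ribbon in $J^1L$ with skeleton $L$. The parametric Legendrian neighborhood theorem carries this ribbon to a family of ribbons $R$ with skeleta $f_b(L)$. Apply the statement just proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contractible}]
By \cite[Section 4.1 and Appendix A]{MW}, homotopy classes of maps from a closed manifold $X$ to $B\cP(M,\xi)$ correspond to concordance classes of \emph{cocycles}. A cocycle is a locally finite open cover $\{Y_i\}$ of $X$, together with families $V_J\in\cP(\bigcap_{i\in J}Y_i)$ for the finite non-empty sets of indices $J$, such that $V_J\preceq V_{J'}$ whenever $J'\subset J$. A cocycle is concordant to its restriction to any subcover.

An atlas defines a cocycle, in which $V_J$ is the smallest of the pages indexed by $J$. Every cocycle is concordant to one of this form. Indeed, take a partition of unity $\{\chi_i\}$ subordinate to $\{Y_i\}$, and put
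\[
U_J=\Bigl\{\min_{i\in J}\chi_i>\max\bigl(0,\ \max_{i\notin J}\chi_i\bigr)\Bigr\}.
\]
These sets cover $X$, and two of them meet only if their index sets are nested. So the families $V_J|_{U_J}$ form an atlas. Its cocycle and the original one are both restrictions of a single cocycle on the cover $\{Y_i\}\cup\{U_J\}$. That cocycle assigns to a finite collection of indices $i$ and sets $J$ the family $V_{J''}$, where $J''$ is their union.

Theorem \ref{thm:main}, applied to $B=X$ and to $B=X\times\R$, shows that atlases over $X$ exist and that any two are concordant. So there is exactly one homotopy class of maps $X\to B\cP(M,\xi)$. Taking spheres for $X$, we conclude that the CW complex $B\cP(M,\xi)$ is contractible.
\end{proof}

\begin{remark}\label{rem:weak}
Part (2) of Theorem \ref{thm:BHH} was used only through Lemma \ref{lm:common}. If $\preceq$ is replaced everywhere by inclusion, then any page containing $R$ is a bound, and this lemma is not needed. With that coarser order, Theorem \ref{thm:main} and its corollaries follow from the existence theorem of \cite{HH} alone. They then also hold, with the same proof, for the Weinstein pages of arbitrary supporting open books.
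\end{remark}

\end{document}
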